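\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imm}{\operatorname{Im}}

\begin{document}

\title{\bf On the absolute continuity of periodic operators with variable metric on $\R^3$: a complex normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}
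\maketitle

\begin{abstract}
We consider on $\R^3$ the periodic operator
\[
H=e^{-f_1}\big[(D-A)\cdot e^{f_2}G\,(D-A)+W\big],\qquad D=-\ii\nabla ,
\]
with real analytic coefficients. We show that its spectrum is purely absolutely continuous for every matrix $G(x)$ in a fixed neighbourhood of the identity. No symmetry is assumed, and $f_1,f_2,A,W$ may be arbitrarily large. In dimension $d\geq4$ we obtain the same conclusion up to energies which are exponentially large in an inverse power of the size of $G-I$. The proof constructs a complete system of quasimodes for one complex Floquet parameter.
\end{abstract}

\section{Introduction}\label{intro}

Fix a lattice $\Gamma$ of maximal rank in $\R^d$, $d\geq3$, and put $\T^d_\Gamma:=\R^d/\Gamma$. We are concerned with the operator
\begin{equation}\label{ope}
H:=e^{-f_1}\big[(D-A)\cdot e^{f_2}G\,(D-A)+W\big]
\quad\text{on }L^2(\R^d,e^{f_1}dx),
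\end{equation}
where the functions $f_1,f_2,W$, the vector field $A$ and the positive symmetric matrix $G$ are real and $\Gamma$-periodic. Magnetic Schr\"odinger operators, acoustic operators and Laplace--Beltrami operators of periodic metrics all have this form. A central conjecture in the theory of periodic operators states that, for sufficiently regular coefficients, the spectrum of $H$ is absolutely continuous \cite[Conjecture 6.13]{Kuc16}. Since there is no singular continuous spectrum, the problem is to exclude eigenvalues, that is, flat bands. We do so for $d=3$ and for \emph{every} analytic $G$ close to the identity.

For $-\Delta+W$ the conjecture was proved by Thomas \cite{Tho73}, who introduced the use of complex Floquet parameters. Sobolev \cite{Sob99} treated magnetic potentials in all dimensions, and scalar matrices $G$ can be reduced to that case (see \cite{BS00,KL02}). In the plane, isothermal coordinates allow one to deal with general metrics \cite{Mor98,SS03}. For $d\geq3$ some regularity is necessary: Filonov \cite{Fil01} found a counterexample with H\"older coefficients.

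For $d\geq3$ and non scalar $G$ the known positive results are of three kinds. Some require a special structure: invariance under a reflection in Friedlander's theorem \cite{Fri02}, a metric conformal to a product in the work of Krupchyk and Uhlmann \cite{KU17}. Others exclude eigenvalues near the bottom of the spectrum \cite{AKS23,DG23}. Finally, flat bands have recently been excluded for generic coefficients \cite{Gen26}. To our knowledge, no \emph{open} set of metrics was known on which the conjecture holds at all energies, not even an analytic neighbourhood of the flat metric. The present paper provides such a set in dimension three.

Our starting point is the work of Bambusi, Langella and Montalto \cite{BLM20}. They put in normal form a perturbation of $(-\Delta)^{M/2}$ of order smaller than $M$, in the non resonant region of phase space, and obtain quasimodes for most of the eigenvalues on $\T^d_\Gamma$ (the resonant zones are studied in \cite{BLM22}). We keep their plan: normal form, measure estimate, quasimodes. However, a perturbation of the metric has the same order as the Laplacian, and a flat band can be excluded only by controlling \emph{all} the modes. Two observations make this possible. First, in dimension three a complex Floquet parameter can be chosen so that the characteristic set meets no resonance of any order. Second, the resulting quasimodes are complete, although they differ from plane waves by exponentially large factors.

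Several ingredients come from earlier work. The classical iteration is Kolmogorov's \cite{Kol54}, with Lipschitz dependence on the frequency in the spirit of \cite{Pos82}. KAM theory with complex frequencies appears in \cite{Mos95,CMS14}. Complex invariant tori were used in non selfadjoint spectral theory by Melin and Sj\"ostrand \cite{MS03}. Gauge transformations depending on the point of the characteristic set were used in \cite{Sob99,KL02} to remove a magnetic potential.

The conjecture is not proved here in full. Analyticity and the smallness of $G-I$ are both essential to the argument, and for $d\geq4$ we reach only a finite, exponentially large, range of energies.

Section \ref{main} contains the statements and Section \ref{scheme} an informal account of the proof. Section \ref{tools} collects the tools, including the completeness criterion. The normal form and the measure estimates are in Section \ref{nfs}, and the proofs are concluded in Section \ref{fine}.

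\section{Main result}\label{main}

Let $\Gamma^*:=\{m\in\R^d: m\cdot \ell\in2\pi\mathbb Z\ \ \forall \ell\in\Gamma\}$. For $z,z'\in\C^d$ we write $z\cdot z':=\sum_j z_jz'_j$, without complex conjugation. The measure on $\T^d_\Gamma$ is normalized, and $\langle f\rangle$ is the average of $f$.

\begin{definition}
For $\rho>0$, $\cO_\rho$ is the space of bounded $\Gamma$-periodic holomorphic functions on $\{x\in\C^d:|\Imm x|<\rho\}$, with the supremum norm $|\cdot|_\rho$. The norm of a vector or matrix valued function is the sum of the norms of its entries.
\end{definition}

\begin{theorem}\label{maint}
Let $d=3$ and $\rho>0$. There exists $\eps_0=\eps_0(\Gamma,\rho)>0$ with the following property. Let $f_1,f_2,A,W$ and the symmetric matrix $G$ belong to $\cO_\rho$ and be real on $\R^3$. If
\[
|G-I|_\rho\leq\eps_0 ,
\]
then the spectrum of the operator \eqref{ope} is purely absolutely continuous.
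\end{theorem}

This follows from a statement which does not require selfadjointness. Consider
\begin{equation}\label{L}
L:=\sum_{j,l}G_{jl}(x)D_jD_l+b(x)\cdot D+V(x),
\end{equation}
with complex coefficients in $\cO_\rho$ and $G$ symmetric. For $k\in\C^d$ let
\[
L(k):=e^{-\ii k\cdot x}Le^{\ii k\cdot x}:\ H^2(\T^d_\Gamma)\to L^2(\T^d_\Gamma).
\]

\begin{theorem}\label{invt}
There exist $\eps_0,C_0>0$, depending only on $\Gamma$ and $\rho$, such that the following holds.
\begin{itemize}
\item[(i)] Let $d=3$ and $|G-I|_\rho\leq\eps_0$. For every
\[
\tau\geq\tau_0:=C_0\big(1+|b|_\rho+|V|_\rho^{1/2}\big)
\]
there is $k\in\C^3$ with $\tau\leq|\Imm k|\leq2\tau$ such that $L(k)$ is invertible.
\item[(ii)] Let $d\geq4$, $0<\eps\leq\eps_0$ and $|G-I|_\rho\leq\eps$. If $|b|_\rho+|V|_\rho\leq\exp(\eps^{-1/(5d+10)})$, then $L(k)$ is invertible for some $k\in\C^d$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{high}
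Let $d\geq4$ and fix $f_1,f_2,A,W\in\cO_\rho$, real on $\R^d$. There is $c>0$ such that, for every real symmetric $G$ with $|G-I|_\rho\leq\eps\leq c$, the spectrum of \eqref{ope} is purely absolutely continuous below the energy $c\exp(\eps^{-1/(5d+10)})$.
\end{corollary}

Part (i) also gives the Landis property: solutions cannot decay faster than exponentially.

\begin{corollary}\label{landis}
In the setting of Theorem \ref{invt}(i), if $Lu=0$ on $\R^3$ and $e^{3\tau_0|x|}u\in L^2(\R^3)$, then $u=0$.
\end{corollary}

\begin{remark}
The identity can be replaced by any constant positive matrix, through a linear change of variables.
\end{remark}

\begin{remark}
The smallness condition concerns only the conformal class. Theorem \ref{maint} applies to the Laplace--Beltrami operator of the metric $g=e^{-f}G^{-1}$ for any real $f\in\cO_\rho$: take $e^{f_1}=\sqrt{\det g}$ and $f_2=f_1+f$. It also covers weakly anisotropic acoustic media of arbitrary contrast.
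\end{remark}

\section{Scheme of the proof}\label{scheme}

This section is heuristic and is not used in the proofs.

Write $k=\kappa+\ii\eta/h$, with $\kappa,\eta$ real, $|\eta|\sim1$ and $h$ small. If $L=-\Delta$, then $h^2L(k)$ multiplies $e^{\ii n\cdot x}$, $n\in\Gamma^*$, by $\zeta\cdot\zeta$, where
\[
\zeta=h(n+k)=\xi+\ii\eta .
\]
As a function of $\xi\in\R^d$, this symbol vanishes on a sphere of dimension $d-2$. Thomas chooses $\kappa$ so that the lattice stays away from the sphere, and obtains a lower bound of order $h$. This dominates a potential, which has size $h^2$. It does not dominate a perturbation of the metric, which has a fixed size $\eps$, because $h$ must tend to zero as the energy grows.

We therefore replace the plane waves by functions $e^{\ii(\zeta\cdot x+S(x,\zeta))/h}$, with $S$ periodic and complex. At leading order, $S$ should solve
\begin{equation}\label{HJ}
(\zeta+\nabla S)\cdot G(x)(\zeta+\nabla S)=\alpha(\zeta).
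\end{equation}
Solving \eqref{HJ} involves the small divisors $\omega\cdot m$, $m\in\Gamma^*$, where $\omega=\zeta+O(\eps)$ is the frequency of the invariant torus. For real $\zeta$ the resonances $\omega\cdot m=0$ have codimension one and meet every energy surface, which is why they are cut out in \cite{BLM20}. For complex $\zeta$ they have real codimension two. We need \eqref{HJ} only on the set $\{\xi:\alpha(\xi+\ii\eta)=0\}$, since elsewhere ellipticity suffices. If $d=3$ this set is a \emph{curve}, and for a suitable $\eta$ it avoids all resonances. If $d\geq4$ we can avoid only those with $|m|$ smaller than an inverse power of $\eps$.

In this way the range of $L(k)$ is shown to contain functions
\[
\big(1+O(\eps)\big)\,e^{\ii n\cdot x+\ii S_n(x)},\qquad n\in\Gamma^* ,
\]
where $S_n$ has size $\eps/h$. They are very far from plane waves. But their pairings with the functions $e^{-\ii m\cdot x-\ii S_m}$ involve only the differences $S_n-S_m=O(\eps|n-m|)$, and analyticity in $x$ absorbs the corresponding growth. It follows that they form a basis, so that $L(k)$ is onto.

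\section{Some results on periodic analytic functions}\label{tools}

Let $\cP$ be a metric space of parameters. Let $\cA$ be the Banach algebra of bounded Lipschitz functions $\cP\to\C$, with norm $\|a\|:=\sup|a|+\operatorname{Lip}a$. For $f=\sum_{m\in\Gamma^*}\hat f(m)e^{\ii m\cdot x}$ with $\hat f(m)\in\cA$ we set
\[
\|f\|_r:=\sum_m\|\hat f(m)\|e^{r|m|},\qquad
[f]_r:=\sum_m\sup_{\cP}|\hat f(m)|\,e^{r|m|}.
\]
Norms of vectors and matrices are again sums over the entries. We denote by $X_r$ the space of functions with $\|f\|_r<\infty$ which do not depend on parameters. Note that $\cO_\rho$ embeds continuously in $X_{\rho/2}$. We write $\Pi_K$ for the projector on the modes $|m|\leq K$.

The constants implicit in $\lesssim$ may depend on $\Gamma$, on the initial width of analyticity, and on the constant $\gamma$ of Section \ref{nfs}. They never depend on $\cP$, $\eps$, $h$, $K$, $N$, $b$ or $V$.

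\begin{lemma}\label{norms}
For $r,\sigma>0$ one has
\[
\|fg\|_r\leq\|f\|_r\|g\|_r,\quad
\|\nabla f\|_{r}\lesssim\sigma^{-1}\|f\|_{r+\sigma},\quad
\|f-\Pi_Kf\|_r\leq e^{-\sigma K}\|f\|_{r+\sigma}.
\]
The same holds for $[\,\cdot\,]$. If $u,\tilde u$ are vector valued and $\|u\|_r,\|\tilde u\|_r\leq\sigma$, then
\begin{align*}
\|f\circ(\id+u)\|_r&\leq\|f\|_{r+\sigma},\\
\|f\circ(\id+u)-f\circ(\id+\tilde u)\|_r&\leq\sigma^{-1}\|f\|_{r+2\sigma}\|u-\tilde u\|_r .
\end{align*}
\end{lemma}

\begin{proof}
The first three bounds follow from the definition. By the algebra property, $\|e^{\ii m\cdot u}\|_r\leq e^{\sigma|m|}$ and $\|e^{\ii m\cdot u}-e^{\ii m\cdot\tilde u}\|_r\leq|m|e^{\sigma|m|}\|u-\tilde u\|_r$. Sum over $m$ and use $|m|\leq\sigma^{-1}e^{\sigma|m|}$.
\end{proof}

We use the vector valued form of Whitney's extension theorem, see \cite{JLS86}. The bound on the supremum is obtained by composing with the radial retraction onto a ball.

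\begin{lemma}\label{ext}
A bounded Lipschitz map from a subset of $\R^n$ to a Banach space extends to $\R^n$, with supremum and Lipschitz constant increased at most by a factor depending only on $n$.
\end{lemma}

The next lemma is the completeness criterion. It contains no assumption on the size of the individual functions $S_n$.

\begin{lemma}\label{basis}
For every $r>0$ there is $\theta>0$ with the following property. Let $S_n,w_n\in X_r$, $n\in\Gamma^*$, be such that $S_n=0$ for all but finitely many $n$, and
\[
\|S_n-S_m\|_r\leq\theta|n-m|,\qquad\|w_n\|_r\leq\theta\qquad\forall n,m .
\]
Then the functions $F_n:=(1+w_n)e^{\ii n\cdot x+\ii S_n}$ form a Riesz basis of $L^2(\T^d_\Gamma)$.
\end{lemma}

\begin{proof}
Define $\mathcal F:\ell^2(\Gamma^*)\to L^2$ and $\mathcal G:L^2\to\ell^2(\Gamma^*)$ by
\[
\mathcal Fc:=\sum_nc_nF_n,\qquad
(\mathcal Gu)_m:=\big\langle u\,e^{-\ii m\cdot x-\ii S_m}\big\rangle .
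\]
For all but finitely many $n$ one has $|\hat F_n(m)|\leq(1+\theta)e^{-r|m-n|}$, so $\mathcal F$ is bounded by Schur's test. The operator $\mathcal G$ differs from the Fourier transform by an operator of finite rank. Hence it is Fredholm of index zero.

The entry $(m,n)$ of $\mathcal G\mathcal F-I$ is the Fourier coefficient of index $m-n$ of $(1+w_n)e^{\ii(S_n-S_m)}-1$. Its modulus is therefore at most
\[
e^{-r|n-m|}\big((1+\theta)e^{\theta|n-m|}-1\big).
\]
The sum of this expression over $n-m\in\Gamma^*$ tends to zero as $\theta\to0$. For small $\theta$, Schur's test gives $\|\mathcal G\mathcal F-I\|<1$, so $\mathcal G\mathcal F$ is invertible. In particular $\mathcal G$ is onto and, having index zero, it is invertible. Thus $\mathcal F$ is invertible.
\end{proof}

\section{The normal form theorem and its proof}\label{nfs}

Given $\gamma>0$ and $1\leq K\leq\infty$, the set of non resonant frequencies is
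\[
\Omega_K:=\Big\{\omega\in\C^d:\ |\omega|\leq4,\ \ |\omega\cdot m|\geq\frac{\gamma}{|m|^{d}}\ \ \forall m\in\Gamma^*,\ 0<|m|\leq K\Big\}.
\]
For $\zeta\in\C^d$, $h>0$ and a periodic function $S$, let $\varphi=\zeta\cdot x+S$ and
\begin{equation}\label{R}
\begin{aligned}
R&:=e^{-\ii\varphi/h}\,h^2L\,e^{\ii\varphi/h}\\
&=(\zeta+\nabla S)\cdot G(\zeta+\nabla S)+hb\cdot(\zeta+\nabla S)-\ii h\,G{:}\nabla^2S+h^2V,
\end{aligned}
\end{equation}
where $G{:}\nabla^2S=\sum G_{jl}\partial_j\partial_lS$. When $S$ is a given function of $\zeta$ we write $R(\zeta)$.

\begin{theorem}\label{normalform}
Fix $\gamma,\rho>0$. There exist $r,\eps_1,C_1>0$ with the following property. Let $0<\eps\leq\eps_1$ and
\begin{equation}\label{small}
|G-I|_\rho\leq\eps,\qquad h+h|b|_\rho+h^2|V|_\rho\leq\eps .
\end{equation}
Let either $K=N=\infty$, or $K<\infty$ and $N\in\N$ satisfy
\begin{equation}\label{KN}
K\geq C_13^N\log(1/\eps),\qquad \exp\big(-(3/2)^N\big)\leq h^d .
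\end{equation}
Then there are maps $\omega:\C^d\to\C^d$, $\alpha:\C^d\to\C$ and $S:\C^d\to X_{2r}$ such that:
\begin{itemize}
\item[(a)] the maps $\omega(\zeta)-\zeta$, $\alpha(\zeta)-\zeta\cdot\zeta$ and $S(\zeta)$ vanish for $|\zeta|\geq5$, and have supremum and Lipschitz constant at most $C_1\eps$;
\item[(b)] if $\omega(\zeta)\in\Omega_K$, then $\|R(\zeta)-\alpha(\zeta)\|_r\leq C_1h^d$.
\end{itemize}
\end{theorem}

Here $N$ is the number of steps of the iteration. For $d=3$ only the case $K=N=\infty$ is needed. We prove the theorem in the next two subsections, and study the zero set of $\alpha$ in the third.

\subsection{The classical iteration}

In this subsection $\omega:\cP\to\Omega_K$ is a map with Lipschitz constant at most one. All functions may depend on the parameter and are complex valued.

\begin{proposition}\label{kam}
Fix $0<r\leq1$. Let $p(x,\xi)=\xi\cdot G(x)\xi+\beta(x)\cdot\xi+q(x)$, with $G$ symmetric and
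\[
\|G-I\|_r+\|\beta\|_r+\|q\|_r\leq\eps ,
\]
where $\eps$ is small enough in terms of $\Gamma,\gamma,r$. Let $K=N=\infty$, or $K\geq16r^{-1}3^N\log(1/\eps)$. Then there are $\zeta\in\cA^d$, $\alpha\in\cA$ and a periodic $S$ such that
\begin{gather*}
\|\zeta-\omega\|+\|\alpha-\omega\cdot\omega\|+\|S\|_{r/3}\lesssim\eps,\\
\|p(\cdot,\zeta+\nabla S)-\alpha\|_{r/3}\lesssim\exp\big(-(3/2)^N\big),
\end{gather*}
the last quantity being zero if $N=\infty$. The values of $\zeta,\alpha,S$ at a point of $\cP$ depend only on $K,N$ and on the values of $\omega,G,\beta,q$ at that point.
\end{proposition}

The homological equations are solved by the operator
\[
\cI f:=\sum_{0<|m|\leq K}\frac{\hat f(m)}{\ii\,\omega\cdot m}e^{\ii m\cdot x},\qquad
\omega\cdot\nabla\cI f=\Pi_Kf-\langle f\rangle .
\]
Since $\|(\omega\cdot m)^{-1}\|\leq\gamma^{-1}|m|^d+\gamma^{-2}|m|^{2d+1}$, one has
\begin{equation}\label{div}
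\|\cI f\|_{s-\sigma}\lesssim\sigma^{-(2d+1)}\|f\|_s,\qquad 0<\sigma<s\leq1 .
\end{equation}

One step of the iteration acts on a Hamiltonian
\begin{equation}\label{P}
P(x,\xi)=\alpha+e(x)+2(\omega+a(x))\cdot\xi+\xi\cdot Q(x)\xi ,
\end{equation}
with $\alpha\in\cA$ and $Q$ symmetric. We define successively
\begin{gather*}
\chi:=-\tfrac12\cI e,\qquad c:=-\langle Q\rangle^{-1}\langle a+Q\nabla\chi\rangle,\qquad w:=c+\nabla\chi,\\
f:=a+Qw,\qquad u:=\cI f,\qquad U:=\id+u .
\end{gather*}
The choice of $c$ gives $\langle f\rangle=0$. With $J$ the Jacobian matrix of $U$, the new Hamiltonian is
\[
P^+(y,\xi):=P\big(U(y),\,w(U(y))+J(y)^{-T}\xi\big).
\]

\begin{lemma}\label{step}
Let $\mu:=6d+6$, $0<4\sigma<s\leq1$, $\|Q-I\|_s\leq1/2$ and $\delta:=\|e\|_s+\|a\|_s$. If $\sigma^{-\mu}\delta$ is small enough, then $P^+$ has the form \eqref{P}, and
\begin{gather*}
\|e^+\|_{s-4\sigma}+\|a^+\|_{s-4\sigma}\lesssim\sigma^{-\mu}\delta\,(\delta+e^{-\sigma K}),\\
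\|\alpha^+-\alpha\|+\|Q^+-Q\|_{s-4\sigma}+\|c\|+\|\chi\|_{s-\sigma}+\sigma^{-1}\|u\|_{s-3\sigma}\lesssim\sigma^{-\mu}\delta .
\end{gather*}
\end{lemma}

\begin{proof}
The matrix $\langle Q\rangle$ is inverted by a Neumann series. By \eqref{div} and Lemma \ref{norms},
\begin{gather*}
\|\chi\|_{s-\sigma}+\|c\|+\|w\|_{s-2\sigma}+\|f\|_{s-2\sigma}\lesssim\sigma^{-(2d+2)}\delta,\\
\sigma^{-1}\|u\|_{s-3\sigma}+\|J-I\|_{s-4\sigma}\lesssim\sigma^{-(4d+4)}\delta .
\end{gather*}
In particular $\|u\|_{s-3\sigma}\leq\sigma$ and $\|J-I\|_{s-4\sigma}\leq1/2$. Using $2\omega\cdot\nabla\chi=\langle e\rangle-\Pi_Ke$ and $J\omega=\omega+\Pi_Kf$, one finds
\begin{align*}
\alpha^+&=\alpha+\langle e\rangle+2\omega\cdot c, &
e^+&=(e-\Pi_Ke+2a\cdot w+w\cdot Qw)\circ U,\\
a^+&=J^{-1}(f\circ U-\Pi_Kf), &
Q^+&=J^{-1}(Q\circ U)J^{-T}.
\end{align*}
The estimates follow from Lemma \ref{norms}, after writing $f\circ U-\Pi_Kf=(f\circ U-f)+(f-\Pi_Kf)$.
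\end{proof}

\begin{proof}[Proof of Proposition \ref{kam}]
The Hamiltonian $P_0(y,\xi):=p(y,\omega+\xi)$ has the form \eqref{P}, with $\alpha_0=\omega\cdot\omega$, $Q_0=G$ and $\delta_0\leq C\eps$. We iterate Lemma \ref{step} with
\[
\sigma_n:=2^{-n-4}r,\qquad s_0:=r,\qquad s_{n+1}:=s_n-4\sigma_n>r/2 .
\]
For $n<N$ the assumption on $K$ gives $e^{-\sigma_nK}\leq\eps^{(3/2)^n}$. If $\eps$ is small, then $\sigma_n^{-\mu}\eps^{(3/2)^n/2}$ is small uniformly in $n$. By induction,
\[
\delta_n\leq C\eps^{(3/2)^n}\quad(n\leq N),\qquad\sum_{n<N}\sigma_n^{-\mu}\delta_n\lesssim\eps ,
\]
and the hypotheses of the lemma hold at every step.

To keep track of the transformations, put $U_0:=\id$, $\Phi_0:=\omega\cdot y$ and
\[
U_{n+1}:=U_n\circ U,\qquad\Phi_{n+1}:=(\Phi_n+c\cdot y+\chi)\circ U,
\]
where $c,\chi,U$ are those of the step from $P_n$ to $P_{n+1}$. By the chain rule,
\begin{equation}\label{chain}
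P_n(y,\xi)=p\big(U_n(y),\,U_n'(y)^{-T}(\nabla\Phi_n(y)+\xi)\big).
\end{equation}
Write $U_n=\id+u_n$ and $\Phi_n=\zeta_n\cdot y+\psi_n$, with $u_n,\psi_n$ periodic. Then
\[
\zeta_{n+1}=\zeta_n+c,\quad u_{n+1}=u+u_n\circ U,\quad\psi_{n+1}=(\psi_n+\chi)\circ U+\zeta_{n+1}\cdot u .
\]
By Lemmas \ref{norms} and \ref{step}, the increments of $\alpha_n,\zeta_n,u_n,\psi_n$ are $\lesssim\sigma_n^{-\mu}\delta_n$ in $\|\cdot\|_{s_{n+1}}$. Hence these sequences converge if $N=\infty$, and in all cases
\[
\|\alpha_N-\omega\cdot\omega\|+\|\zeta_N-\omega\|+\|u_N\|_{r/2}+\|\psi_N\|_{r/2}\lesssim\eps .
\]
Setting $\xi=0$ in \eqref{chain} we get $p(U_N,U_N'^{-T}\nabla\Phi_N)=\alpha_N+e_N$, with $e_\infty=0$.

By Lemma \ref{norms}, the map $v\mapsto-u_N\circ(\id+v)$ is a contraction of the ball $\|v\|_{r/3}\leq r/16$. Its fixed point satisfies $\|v\|_{r/3}\lesssim\eps$, and $Y:=\id+v$ fulfils $U_N\circ Y=\id$. Define $\zeta:=\zeta_N$, $\alpha:=\alpha_N$ and $S:=\zeta\cdot v+\psi_N\circ Y$. Then $\Phi_N\circ Y=\zeta\cdot x+S$, and therefore
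\[
p(x,\zeta+\nabla S)=\alpha+e_N\circ Y .
\]
This gives the estimates. Finally, every operation above acts pointwise in the parameter, through formulas which do not involve $r$ or $\eps$.
\end{proof}

\begin{corollary}\label{dep}
Let $(G,\beta,q)$ and $(G,\beta,\tilde q)$ satisfy the assumptions of Proposition \ref{kam}, with $\eps$ small enough. Then the corresponding solutions fulfil $[S-\tilde S]_{r/3}\lesssim[q-\tilde q]_r$.
\end{corollary}

\begin{proof}
Let $t:=[q-\tilde q]_r/\eps$, which we may assume positive. Endow $\cP\times\{0,1\}$ with the sum of the distance of $\cP$ and of $t|i-j|$, $i,j\in\{0,1\}$. Take the datum $q$ on the first copy of $\cP$ and $\tilde q$ on the second. The assumptions hold with $3\eps$ in place of $\eps$. By the last assertion of the proposition, the solution equals $S$ on the first copy and $\tilde S$ on the second. Its norm is $\lesssim\eps$, whence $[S-\tilde S]_{r/3}\lesssim\eps t$.
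\end{proof}

\subsection{The normal form construction}

\begin{proof}[Proof of Theorem \ref{normalform}]
We take $\cP=\Omega_K$ and treat the term of \eqref{R} containing $\nabla^2S$ by successive approximations. Let $r_1:=\min(1,\rho/2)$, $r_{j+1}:=r_j/4$ and $S^{(0)}:=0$. For $j=1,\dots,d$, let $(\zeta^{(j)},\alpha^{(j)},S^{(j)})$ be given by Proposition \ref{kam}, applied with width $r_j$ to
\[
\beta=hb,\qquad q=q^{(j)}:=h^2V-\ii h\,G{:}\nabla^2S^{(j-1)} .
\]
By \eqref{small} and induction, its assumptions hold with a fixed multiple of $\eps$ in place of $\eps$, provided $\eps_1$ is small and $C_1$ is large. Corollary \ref{dep}, applied with width $r_{j+1}$, gives
\[
[S^{(j+1)}-S^{(j)}]_{r_{j+1}/3}\lesssim[q^{(j+1)}-q^{(j)}]_{r_{j+1}}\lesssim h\,[S^{(j)}-S^{(j-1)}]_{r_j/3}.
\]
Hence $[S^{(d)}-S^{(d-1)}]_{r_d/3}\lesssim h^{d-1}$.

Put $(\zeta,\alpha,S):=(\zeta^{(d)},\alpha^{(d)},S^{(d)})$ and $r:=r_d/8$, and let $p$ be the symbol used at the last stage. By \eqref{R},
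\[
R-\alpha=\big(p(\cdot,\zeta+\nabla S)-\alpha\big)-\ii h\,G{:}\nabla^2\big(S^{(d)}-S^{(d-1)}\big).
\]
Using \eqref{KN} when $N$ is finite, we obtain $\|R-\alpha\|_r\lesssim h^d$ at each point $\omega\in\Omega_K$.

By Lemma \ref{ext}, the maps $\zeta-\omega$, $\alpha-\omega\cdot\omega$ and $S$ (with values in $X_{2r}$) extend from $\Omega_K$ to $\C^d$, with supremum and Lipschitz constant $\lesssim\eps$. Multiply them by a fixed cutoff equal to $1$ for $|\omega|\leq4$ and to $0$ for $|\omega|\geq5$. Then $\omega\mapsto\zeta$ is the identity plus a small contraction. So it is a bi-Lipschitz homeomorphism of $\C^d$, equal to the identity for $|\omega|\geq5$. Taking $\zeta$ as the independent variable, we obtain (a) and (b).
\end{proof}

\subsection{Measure estimates of the non resonant set}

Let $\omega,\alpha$ be as in Theorem \ref{normalform}. Throughout this subsection $C_1\eps$ is assumed smaller than a constant depending only on $d$. For $\eta\in\R^d$ with $1\leq|\eta|\leq2$, define
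\[
Z_\eta:=\{\xi\in\R^d:\alpha(\xi+\ii\eta)=0\}.
\]

\begin{lemma}\label{zeros}
The set $Z_\eta$ is compact and not empty, and $|\xi+\ii\eta|\leq3$ on it. Moreover
\begin{equation}\label{trans}
(1+|\xi|)\dist(\xi,Z_\eta)\lesssim|\alpha(\xi+\ii\eta)|\qquad\forall\xi\in\R^d ,
\end{equation}
and, for $t$ smaller than a constant depending only on $d$,
\begin{equation}\label{sub}
\big|\{\xi\in\R^d:|\alpha(\xi+\ii\eta)|\leq t\}\big|\lesssim t^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=\xi+\ii\eta$. On $Z_\eta$ one has $|\xi|^2\leq|\eta|^2+C_1\eps$, so $|\zeta|\leq3$. Use the cylindrical coordinates
\[
\xi=(|\eta|+s)\nu+s'\eta/|\eta|,\qquad \nu\perp\eta,\quad|\nu|=1,\quad s\geq-|\eta| ,
\]
and put $z=s+\ii s'$. Then $\zeta\cdot\zeta=2|\eta|z+|z|^2$. For fixed $\nu$, on the disc $|z|\leq1/4$, the function $\alpha-2|\eta|z$ has modulus at most $1/2$ and Lipschitz constant at most $1$. By the contraction principle $\alpha$ has exactly one zero $z(\nu)$ in this disc, and there $|\alpha|\geq|z-z(\nu)|$.

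In the region $|z|\geq1/4$ the function $\zeta\cdot\zeta$ does not vanish. Thus $1+|\xi|^2\lesssim|\zeta\cdot\zeta|$ there, with a constant depending only on $d$, and the same holds for $\alpha$. These two bounds give \eqref{trans} and, by Fubini's theorem, \eqref{sub}.
\end{proof}

\begin{proposition}\label{avoid}
There is $\gamma>0$, depending only on $\Gamma$, with the following property. Let $\eps$ be small enough, and let
\[
d=3,\ \ K=\infty\qquad\text{or}\qquad d\geq4,\ \ K=\eps^{-1/(d+2)} .
\]
Then there is $\eta$ with $1\leq|\eta|\leq2$ such that $\omega(\xi+\ii\eta)\in\Omega_K$ for every $\xi\in Z_\eta$.
\end{proposition}

\begin{proof}
The condition $|\omega|\leq4$ follows from Lemma \ref{zeros}.

\emph{The case $d=3$.} For $m\in\Gamma^*\setminus\{0\}$ put $\delta_m:=\gamma|m|^{-4}$ and
\[
B_m:=\big\{\zeta\in\C^3:\ 1\leq|\Imm\zeta|\leq2,\ \ \alpha(\zeta)=0,\ \ |\omega(\zeta)\cdot m|<\gamma|m|^{-3}\big\}.
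\]
We take $\gamma$ so small that $\delta_m\leq1/10$ for all $m$. In the rest of this case $C$ denotes absolute constants.

Choose real orthonormal coordinates with $m$ along the third axis, and set $z_\pm:=\zeta_1\pm\ii\zeta_2$, so that $\zeta\cdot\zeta=z_+z_-+\zeta_3^2$. On $B_m$ one has $1\leq|\zeta|\leq3$ and $|\zeta_3|\leq\delta_m+C_1\eps$. Hence $B_m=B_m^+\cup B_m^-$, where $B_m^\pm$ is the part on which $|z_\pm|\geq1/2$.

Let $\zeta,\zeta'\in B_m^+$. Subtracting the third components of $\omega(\zeta)$ and $\omega(\zeta')$, and then the equations $\alpha(\zeta)=\alpha(\zeta')=0$, we get from Theorem \ref{normalform}(a)
\begin{align*}
|\zeta_3-\zeta_3'|&\leq2\delta_m+C_1\eps|\zeta-\zeta'|,\\
\tfrac12|z_--z_-'|&\leq C|z_+-z_+'|+C|\zeta_3-\zeta_3'|+C_1\eps|\zeta-\zeta'| .
\end{align*}
Since $C_1\eps$ is small, it follows that
\[
|\zeta-\zeta'|\leq C\big(|z_+-z_+'|+\delta_m\big).
\]
The variable $z_+$ ranges in a fixed disc, which is covered by $C\delta_m^{-2}$ squares of side $\delta_m$. So $B_m^+$ is covered by $C\delta_m^{-2}$ balls of radius $C\delta_m$, and the same holds for $B_m^-$. Consequently the set $\Imm B_m\subset\R^3$ has outer measure at most $C\delta_m^{-2}\delta_m^3=C\delta_m$.

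The union of these sets has outer measure at most $C\gamma\sum_{m\neq0}|m|^{-4}$. For small $\gamma$ this is less than the volume of the shell $1\leq|\eta|\leq2$. Any $\eta$ in the shell and outside the union has the required property.

\emph{The case $d\geq4$.} Since $\sum_{m\neq0}|m|^{-d-1}<\infty$, for small $\gamma$ there is $\eta$ in the shell with $|\eta\cdot m|\geq2\gamma|m|^{-d}$ for all $m\neq0$. For $0<|m|\leq K$ and small $\eps$,
\[
|\omega(\xi+\ii\eta)\cdot m|\geq|\eta\cdot m|-C_1\eps|m|\geq\gamma|m|^{-d}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{maint} and \ref{invt}}\label{fine}

\begin{proof}[Proof of Theorem \ref{invt}]
\emph{Step 1: the parameters.} Fix $\gamma$ as in Proposition \ref{avoid}, and take $\eps_0$ small.

In case (i) put $\eps:=\eps_0$, $C_0:=3/\eps_0$, $h:=1/\tau$ and $K=N=\infty$. Then \eqref{small} holds.

In case (ii) put $h:=\exp(-\eps^{-1/(4d+8)})$ and $K:=\eps^{-1/(d+2)}$. Then \eqref{small} holds for small $\eps$. Let $N$ be the largest integer with $C_13^N\log(1/\eps)\leq K$. Since $\log_3(3/2)>1/3$, for small $\eps$ one has $(3/2)^N\geq K^{1/3}=\eps^{-1/(3d+6)}$, and \eqref{KN} follows.

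In both cases, let $\omega,\alpha,S$ be given by Theorem \ref{normalform} and $\eta$ by Proposition \ref{avoid}.

\emph{Step 2: the error on the whole plane $\Imm\zeta=\eta$.} We claim that
\begin{equation}\label{all}
\|R(\zeta)-\alpha(\zeta)\|_r\lesssim\eps|\alpha(\zeta)|+h^d\qquad\forall\zeta\in\R^d+\ii\eta .
\end{equation}
By \eqref{R},
\begin{align*}
R-\alpha={}&\zeta\cdot(G-I)\zeta+2\zeta\cdot G\nabla S+\nabla S\cdot G\nabla S-(\alpha-\zeta\cdot\zeta)\\
&+hb\cdot(\zeta+\nabla S)-\ii h\,G{:}\nabla^2S+h^2V .
\end{align*}
By \eqref{small} and Theorem \ref{normalform}(a), on the ball $|\zeta|\leq7$ this is a Lipschitz map into $X_r$ with constant $\lesssim\eps$. On $Z_\eta+\ii\eta$ its norm is $\lesssim h^d$, by Proposition \ref{avoid} and Theorem \ref{normalform}(b). Hence, for $\zeta=\xi+\ii\eta$ in the ball,
\[
\|R(\zeta)-\alpha(\zeta)\|_r\lesssim\eps\dist(\xi,Z_\eta)+h^d ,
\]
and \eqref{all} follows from \eqref{trans}. For $|\zeta|\geq7$ the norm is $\lesssim\eps|\zeta|^2$, while \eqref{trans} gives $|\zeta|^2\lesssim|\alpha(\zeta)|$. This proves the claim.

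\emph{Step 3: the real part of $k$.} For $\kappa$ in a fundamental cell of $\Gamma^*$ put
\[
\zeta_n:=h(n+\kappa)+\ii\eta,\qquad n\in\Gamma^* .
\]
By \eqref{sub}, the set of those $\kappa$ for which $|\alpha(\zeta_n)|\leq t$ for some $n$ has measure $\lesssim h^{-d}t^2$. Take $t=ch^{d/2}$, with $c>0$ so small that this is less than the volume of the cell. We can then fix $\kappa$ such that
\begin{equation}\label{lower}
|\alpha(\zeta_n)|>ch^{d/2}\qquad\forall n\in\Gamma^* .
\end{equation}
Set $k:=\kappa+\ii\eta/h$, so that $1/h\leq|\Imm k|\leq2/h$.

\emph{Step 4: the quasimodes.} Let $S_n:=S(\zeta_n)/h$ and $\phi_n:=e^{\ii n\cdot x+\ii S_n}$, a smooth function on $\T^d_\Gamma$. By \eqref{R},
\[
h^2L(k)\phi_n=\alpha(\zeta_n)(1+w_n)\phi_n,\qquad
w_n:=\frac{R(\zeta_n)-\alpha(\zeta_n)}{\alpha(\zeta_n)} .
\]
From \eqref{all}, \eqref{lower} and $h\leq\eps$ we get $\|w_n\|_r\lesssim\eps+h^{d/2}\lesssim\eps$. By Theorem \ref{normalform}(a), $S_n=0$ for all but finitely many $n$, and
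\[
\|S_n-S_m\|_r\leq C_1\eps h^{-1}|\zeta_n-\zeta_m|=C_1\eps|n-m| .
\]
If $\eps_0$ is small, Lemma \ref{basis} shows that the functions $(1+w_n)\phi_n$ form a basis of $L^2(\T^d_\Gamma)$. They all belong to the range of $L(k)$, which is therefore dense.

Finally, $L(k):H^2\to L^2$ is the sum of the invertible operator $1-\Delta$, of an operator of small norm and of a compact operator. So it is Fredholm of index zero. Having dense range, it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maint} and Corollary \ref{high}]
We use the standard fact that a selfadjoint periodic elliptic operator with smooth coefficients has no singular continuous spectrum (see \cite{GN98} and \cite[Section 6]{Kuc16}). It remains to exclude eigenvalues.

For $E\in\R$ one has $H-E=e^{f_2-f_1}L$, where $L$ has the form \eqref{L} with the same matrix $G$, and
\[
|b|_{\rho/2}+|V|_{\rho/2}\leq C(1+|E|).
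\]
Here $C$ depends only on $d$, $\rho$ and the norms of $f_1,f_2,A,W$, and we may assume $H\geq-C$. Apply Theorem \ref{invt} with $\rho/2$ in place of $\rho$. It shows that $L(k)$ is invertible for some $k\in\C^d$. This holds for every $E$ if $d=3$, and for $-C\leq E\leq c\exp(\eps^{-1/(5d+10)})$ if $d\geq4$ and $c$ is small.

Since $L(k)$ is an entire family of Fredholm operators of index zero, the set where it is not invertible is then a proper analytic subset of $\C^d$. Such a set meets $\R^d$ in a set of measure zero. If $u\in L^2(\R^d)$ and $Hu=Eu$, the Floquet transform
\begin{equation}\label{floq}
u_k(x):=\sum_{\ell\in\Gamma}u(x+\ell)e^{-\ii k\cdot(x+\ell)}
\end{equation}
belongs to the kernel of $L(k)$ for almost every real $k$. Thus $u_k=0$ almost everywhere, and $u=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{landis}]
The series \eqref{floq} defines a holomorphic function of $k$ on the tube $|\Imm k|<3\tau_0$, with values in $L^2(\T^3_\Gamma)$. By elliptic regularity $u_k\in H^2$, and $L(k)u_k=0$. By Theorem \ref{invt}(i), $L(k)$ is invertible at a point of the tube, hence on a nonempty open subset of it. So $u_k$ vanishes on that subset, and therefore identically. It follows that $u=0$.
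\end{proof}

\end{document}
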